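\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\var}{\varepsilon}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\re}{Re}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{condition}[thm]{Condition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Krein's extension problem in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Krein's extension theorem for positive definite functions fails on
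every bounded open subset of $\R^n$, $n\geqslant2$, and in particular on the disc.
The obstruction lies in the Taylor polynomial of order six at the origin.
We determine the convex domains, the Denjoy--Carleman classes and the symmetry
groups for which the extension theorem does hold.
Local non-extension is also proved on all Lie groups of dimension at least two
and on symmetric spaces of higher rank.
\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

Positive definite functions are the covariances of stationary random fields.
When a field is observed on a region $\Omega$, its covariance is known only at
the differences of points of $\Omega$. The extension problem asks whether every
function that looks like a covariance on $\Omega$ comes from a stationary field
on the whole space.

Let $\Omega\subset\R^n$ be a non-empty open set. We denote by $\PD(\Omega)$ the
cone of continuous functions $f:\Omega-\Omega\to\C$ such that
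\begin{equation}\label{0.1}
\sum_{j,k}c_j\overline{c}_k\,f(x_j-x_k)\geqslant0
\end{equation}
for all finite families $x_j\in\Omega$, $c_j\in\C$. By Bochner's theorem,
$\PD(\R^n)$ consists of the functions
\begin{equation}\label{0.2}
F(x)=\int_{\R^n}e^{ix\cdot\xi}\,d\nu(\xi),\qquad
\text{$\nu$ a finite positive measure}.
\end{equation}
We say that $\Omega$ has the \textbf{\emph{extension property}} if every
$f\in\PD(\Omega)$ is the restriction of a function \eqref{0.2}. We call $f$
\textbf{\emph{locally extendable}} if it agrees with a function \eqref{0.2} on
some neighborhood of $0$.

Krein \cite{Kr} proved in 1940 that intervals have the extension property.
Strips have it as well; this goes back to Liv\v{s}ic, and we refer to
Devinatz \cite{De} and Eskin \cite{Es} for results of this type. In the opposite
direction, Calder\'on--Pepinsky \cite{CP} and Rudin \cite{Ru1} showed that the
analogous property fails for large squares in $\Z^2$. They used Hilbert's theorem
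\cite{Hi} that a non-negative polynomial need not be a sum of squares. Rudin
carried the failure over from lattice cubes to cubes in $\R^n$, $n\geqslant2$.
The finite subsets of $\Z^2$ were later analyzed by Gabardo \cite{Ga} and
Bakonyi--N{\ae}vdal \cite{BN}.

For the Euclidean ball, Rudin \cite{Ru2} obtained a positive result: every
\emph{radial} element of $\PD(B)$ extends. To our knowledge it has remained open
whether the symmetry can be dropped, even for the disc, and whether any bounded
open set in dimension at least two has the extension property. We refer to
\cite{Sa} for the history of the problem, and to \cite{JN} for a criterion in
terms of commuting self-adjoint operators.

Our method makes no use of a lattice, or of the shape of $\Omega$. Put
$D=-i\partial$. If the function \eqref{0.2} is smooth near $0$, then
$P(D)F(0)=\int P\,d\nu$ is non-negative for every non-negative polynomial $P$.
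For a smooth $f\in\PD(\Omega)$, on the other hand, differentiating \eqref{0.1}
gives this inequality only when $P$ is a sum of squares. We show that on a small
ball there is essentially no further constraint on a finite jet. A polynomial
whose jet is strictly positive on squares becomes positive definite on a ball of
radius $r$ after we add a Sobolev reproducing kernel of scale $r$, and the added
term can be taken so small that it hardly changes the jet.

Our main result is the following.

\begin{thm}\label{t0.1}
Let $n\geqslant2$ and let $\Omega\subset\R^n$ be a non-empty bounded open set.
\begin{itemize}
\item[(i)] There exist a real function $f\in\cC^\infty(\R^n)$ and a non-negative
polynomial $P$ of degree six such that
\begin{equation}\label{0.3}
f|_{\Omega-\Omega}\in\PD(\Omega),\qquad P(D)f(0)<0 .
\end{equation}
This function is not locally extendable. In particular, $\Omega$ does not have
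the extension property.
\item[(ii)] The locally extendable functions form a meagre subset of
$\PD(\Omega)$, for the topology of locally uniform convergence.
\item[(iii)] If $\Omega$ is convex and contains $0$, there is a smooth element of
$\PD(\Omega)$ whose germ at $0$ is not the germ of an element of $\PD(t\Omega)$
for any $t>1$.
\end{itemize}
\end{thm}

It follows that the classical positive results are sharp, in three senses.
A convex domain has the extension property if and only if it is bounded in at
most one direction (Theorem \ref{t3.2}). On a bounded domain, extension holds
within a Denjoy--Carleman class if and only if the class is quasi-analytic
(Theorem \ref{t2.5}). On the ball, it holds for the functions invariant under a
closed group $K\subset O(n)$ if and only if $K$ is transitive on the sphere
(Corollary \ref{c4.3}). In each case the ``if'' part is classical, or follows
quickly from classical results, and our contribution is the ``only if'' part.
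The construction also applies to homogeneous manifolds (Theorem \ref{t4.2}).

Two ingredients come from earlier work. Functionals that are positive on squares
but are not given by a measure were found by Berg--Christensen--Jensen
\cite{BCJ} and Schm\"udgen \cite{Sm2}, and an explicit one by Friedrich
\cite{Fr}. The idea of shrinking a fixed polynomial which is not a sum of squares
was used by Scheiderer \cite{Sc} to disprove degree bounds for sums of squares.
For Lie groups, the algebraic counterpart of our result is studied by
Schm\"udgen \cite{Sm1}, and locally defined positive definite functions by
Jorgensen \cite{Jo}.

The paper is arranged as follows. Section \ref{s1} contains the kernel estimates.
In Section \ref{s2} we prove Theorem \ref{t0.1} and treat the Denjoy--Carleman
classes. Sections \ref{s3} and \ref{s4} deal with unbounded domains and with
homogeneous manifolds.

Throughout, $B_r\subset\R^n$ is the open ball of radius $r$ centered at $0$, and
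$\cP_k$ is the space of polynomials of degree at most $k$. We use the standard
inequality
\begin{equation}\label{0.4}
|F(x)-F(y)|^2\leqslant2F(0)\big(F(0)-\re F(x-y)\big),
\end{equation}
valid for every positive definite function $F$ on an abelian group.

\section{Kernel estimates on $\R^n$}\label{s1}

In this Section we show how a kernel with a positive jet can be corrected to a
positive definite kernel. We keep track of the constants, since the estimates
will be applied to a family of metrics in Section \ref{s4}.

For a real symmetric kernel $Q$ and a real finitely supported measure $\mu$ we
write $Q[\mu]=\iint Q(u,v)\,d\mu(u)\,d\mu(v)$. The kernel is positive definite
on a set $U$ exactly when $Q[\mu]\geqslant0$ for all such $\mu$ supported in $U$.
We fix an integer $m\geqslant1$ and put
\begin{equation}\label{1.1}
N=2m+1,\qquad s=2m+n+3 .
\end{equation}
For $\mu$ supported in $B_r$ we define
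\begin{equation}\label{1.2}
\|\mu\|_r=\sup\big\{|\mu(\varphi(\cdot/r))|\,:\,
\|\varphi\|_{\cC^s(\overline{B}_2)}\leqslant1\big\}.
\end{equation}

\begin{condition}\label{co1}
The kernel $Q$ is real, symmetric and smooth on
$\overline{B}_2\times\overline{B}_2$, and there are $c_0,C_0>0$ such that
\begin{itemize}
\item[(a)] $|\partial_u^\alpha\partial_v^\beta Q|\leqslant C_0$ for
$|\alpha|,|\beta|\leqslant s$;
\item[(b)] the matrix
$\big(\partial_u^\alpha\partial_v^\beta Q(0,0)\big)_{|\alpha|,|\beta|\leqslant m}$
is bounded below by $c_0\,\mathrm{Id}$.
\end{itemize}
\end{condition}

\begin{lemma}\label{l1.2}
Let $Q$ satisfy Condition \ref{co1}. There is $C>0$, depending only on
$n,m,c_0,C_0$, such that for $0<r\leqslant1$ and $\mu$ supported in $B_r$,
\begin{equation}\label{1.3}
Q[\mu]\geqslant-C\,r^{2m+2}\,\|\mu\|_r^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $T_m\varphi$ be the Taylor polynomial of order $m$ of $\varphi$ at $0$.
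We split $\mu=\mu_0+\mu_1$ as distributions, where
\[
\mu_0(\varphi)=\mu(T_m\varphi)=\sum_{|\alpha|\leqslant m}a_\alpha\,
\partial^\alpha\varphi(0),\qquad \mu_1(\varphi)=\mu(\varphi-T_m\varphi).
\]
The function $u\mapsto(\varphi-T_m\varphi)(ru)$ has $\cC^s(\overline{B}_2)$-norm
at most $Cr^{m+1}\|\varphi\|_{\cC^s(\overline{B}_2)}$. For derivatives of order
at most $m$ this is Taylor's formula, and a derivative of order $j>m$ carries
the factor $r^j$. Hence
\begin{equation}\label{1.4}
|\mu_1(\varphi)|\leqslant\tau\,\|\varphi\|_{\cC^s(\overline{B}_2)},\qquad
\tau=Cr^{m+1}\|\mu\|_r .
\end{equation}
We expand $Q[\mu]$ bilinearly in $\mu_0,\mu_1$. Using (b) for the first term,
and (a) with \eqref{1.4} for the others, we get
\[
Q[\mu]\geqslant c_0|a|^2-C|a|\,\tau-C\tau^2\geqslant-C'\tau^2. \qedhere
\]
\end{proof}

Let $X$ be a Riemannian manifold of dimension $n$, and let $H^s(X)$ be the real
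Sobolev space with squared norm $\sum_{j\leqslant s}\|\nabla^j\varphi\|^2_{L^2}$.
Point evaluations are continuous on $H^s(X)$. We call its reproducing kernel $W$
the \textbf{\emph{Sobolev kernel}} of $X$. It is real, symmetric, positive
definite and invariant under isometries. For $X=\R^n$ we have $W(u,v)=w(u-v)$,
with
\begin{equation}\label{1.5}
w(x)=(2\pi)^{-n}\int_{\R^n}
\frac{e^{ix\cdot\xi}\,d\xi}{1+|\xi|^2+\dots+|\xi|^{2s}}\in\cC^{2m}(\R^n).
\end{equation}
A chart $B_3\to X$ is called \textbf{\emph{nearly flat}} if the coefficients of
the metric differ from $\delta_{ij}$ by at most $1/(2n)$ in $\cC^s(B_3)$.

\begin{lemma}\label{l1.3}
There are $c,C>0$, depending only on $n,m$, such that in every nearly flat chart:
\begin{itemize}
\item[(i)] $W[\mu]\geqslant c\,\|\mu\|_1^2$ for $\mu$ supported in $B_1$;
\item[(ii)] for $|\alpha|,|\beta|\leqslant N$, the derivatives
$\partial_u^\alpha\partial_v^\beta W$ are continuous and bounded by $C$ on
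$B_1\times B_1$.
\end{itemize}
\end{lemma}

\begin{proof}
On $B_2$ the Riemannian and Euclidean Sobolev norms are uniformly equivalent.
By the reproducing property, $W[\mu]^{1/2}$ is the norm of $\mu$ as a linear form
on $H^s(X)$. Fix $\chi\in\cC^\infty_0(B_2)$ equal to $1$ on $B_1$. Then
$\mu(\varphi)=\mu(\chi\varphi)$ and
$\|\chi\varphi\|_{H^s}\leqslant C\|\varphi\|_{\cC^s(\overline{B}_2)}$,
which gives (i).

Since $s>N+1+n/2$, the Sobolev inequality yields
$\|\varphi\|_{\cC^{N+1}(\overline{B}_1)}\leqslant C\|\varphi\|_{H^s}$. By duality
and Taylor's formula, the map $u\mapsto W(u,\cdot)\in H^s(X)$ is of class
$\cC^N$ on $B_1$, with derivatives bounded by $C$. Now (ii) follows from
$W(u,v)=\langle W(u,\cdot),W(v,\cdot)\rangle$.
\end{proof}

\begin{prop}\label{p1.4}
There is $r_0\in\,]0,1]$, depending only on $n,m,c_0,C_0$, with the following
property. Let $Q$ satisfy Condition \ref{co1}, and let $W$ be a Sobolev kernel
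written in a nearly flat chart. Then for $0<r\leqslant r_0$ the kernel
\begin{equation}\label{1.6}
Q(u,v)+r^{2m+1}\,W(u/r,v/r)
\end{equation}
is positive definite on $B_r$. The derivatives of total order at most $2m$ of
the second summand are $O(r)$ on $B_r\times B_r$, uniformly in $W$.
\end{prop}

\begin{proof}
By Lemmas \ref{l1.2} and \ref{l1.3}\,(i), the value of \eqref{1.6} on a measure
$\mu$ supported in $B_r$ is at least $(c-Cr)\,r^{2m+1}\|\mu\|_r^2$. The last
assertion follows from Lemma \ref{l1.3}\,(ii).
\end{proof}

We close this Section with two standard facts.

\begin{lemma}\label{l1.5}
{\rm(i)} If $F\in\PD(\R^n)$ is of class $\cC^{2m}$ near $0$, then
$P(D)F(0)\geqslant0$ for every non-negative $P\in\cP_{2m}$.

{\rm(ii)} Let $F$ be a positive definite kernel on a manifold, with reproducing
kernel Hilbert space $\cH_F$. Suppose that in a chart around $x_0$ the
derivatives $\partial_u^\alpha\partial_v^\beta F$, $|\alpha|,|\beta|\leqslant k$,
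exist and are continuous near $(x_0,x_0)$. Then every $h\in\cH_F$ is of class
$\cC^k$ near $x_0$, and
\[
|\partial^\alpha h(x_0)|^2\leqslant\|h\|^2\,
\partial_u^\alpha\partial_v^\alpha F(x_0,x_0),\qquad|\alpha|\leqslant k .
\]
\end{lemma}

\begin{proof}
(i) Write $F$ as in \eqref{0.2}. The integral
$\int\big(2t^{-1}\sin(t\xi_j/2)\big)^{2m}d\nu$ is a central difference quotient
of $F$, and it tends to $D_j^{2m}F(0)$ as $t\to0$. By Fatou's lemma, $\nu$ has
finite moments up to order $2m$. Therefore $P(D)F(0)=\int P\,d\nu\geqslant0$.

(ii) This is \cite[Corollary 4.36]{SC}, applied to the restriction of $F$ to a
neighborhood of $x_0$. The proof there applies equally to complex kernels.
\end{proof}

\section{Positive definite functions on bounded domains}\label{s2}

We construct the counterexample in Section \ref{s2.1} and complete the proof of
Theorem \ref{t0.1} in Section \ref{s2.2}. Section \ref{s2.3} determines how
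regular a counterexample can be.

\subsection{A jet that does not come from a measure}\label{s2.1}

\begin{defn}\label{d2.1}
A linear form $L$ on $\cP_{2m}$ is \textbf{\emph{admissible}} if it is real on
real polynomials, vanishes on the monomials of odd degree, and satisfies
$L(p^2)>0$ for every real non-zero $p\in\cP_m$.
\end{defn}

To an admissible form we associate the real even polynomial
\begin{equation}\label{2.1}
\varphi_L(x)=\sum_{|\alpha|\leqslant2m}L(\xi^\alpha)\,\frac{(ix)^\alpha}{\alpha!}\,.
\end{equation}
Then $P(D)\varphi_L(0)=L(P)$ for $P\in\cP_{2m}$. The kernel
$Q(u,v)=\varphi_L(u-v)$ satisfies Condition \ref{co1}, because for real
$a_\alpha$,
\begin{equation}\label{2.2}
\sum_{|\alpha|,|\beta|\leqslant m}a_\alpha a_\beta\,
\partial_u^\alpha\partial_v^\beta Q(0,0)
=L\Big(\big|\sum_\alpha a_\alpha(i\xi)^\alpha\big|^2\Big).
\end{equation}
We shall use Motzkin's polynomial \cite{Mo},
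\begin{equation}\label{2.3}
M(\xi)=1-3\xi_1^2\xi_2^2+\xi_1^4\xi_2^2+\xi_1^2\xi_2^4,
\end{equation}
which is non-negative by the inequality of arithmetic and geometric means.

\begin{lemma}\label{l2.2}
For $n\geqslant2$ there is an admissible form $L$ on $\cP_6$ with $L(M)<0$.
\end{lemma}

\begin{proof}
Suppose first that $n=2$. Let $L$ vanish on the monomials with an odd exponent,
and put $L(\xi_1^{2a}\xi_2^{2b})=\ell_{ab}$, where $\ell_{ab}=\ell_{ba}$ and
\[
\ell_{00}=1,\quad\ell_{10}=4,\quad\ell_{11}=\ell_{21}=2,\quad
\ell_{20}=32,\quad\ell_{30}=500 .
\]
Then $L(M)=1-6+2+2=-1$. The form $(p,q)\mapsto L(pq)$ on $\cP_3$ splits into four
blocks according to the parities of the exponents. On $\xi_1\xi_2$ it takes the
value $2$. In the bases $(1,\xi_1^2,\xi_2^2)$ and
$(\xi_1,\xi_1\xi_2^2,\xi_1^3)$ its matrices are
\[
\begin{pmatrix}1&4&4\\4&32&2\\4&2&32\end{pmatrix},\qquad
\begin{pmatrix}4&2&32\\2&2&2\\32&2&500\end{pmatrix}.
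\]
Their leading principal minors are $1,16,60$ and $4,4,192$. The fourth block is
obtained from the last one by exchanging the variables. Thus $L$ is admissible.

For $n>2$ we take
$p\mapsto L\big(p(\xi_1,\xi_2,0,\dots,0)\big)+\theta\int p\,e^{-|\xi|^2}d\xi$
with $\theta>0$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t0.1}\,{\rm(i)}]
Take $m=3$ and $L$ as in Lemma \ref{l2.2}. With $w$ from \eqref{1.5}, set
\begin{equation}\label{2.4}
f_r(x)=\varphi_L(x)+r^7\,w(x/r).
\end{equation}
By Proposition \ref{p1.4}, for small $r$ this real $\cC^6$ function belongs to
$\PD(B_r)$, and $M(D)f_r(0)=L(M)+O(r)<0$. We fix such an $r$.

Choose $R$ with $\Omega\subset B_R$. Put $\kappa=r/(R+1)$, $g(x)=f_r(\kappa x)$
and $P(\xi)=M(\xi/\kappa)$. Then $g\in\PD(B_{R+1})$ and $P(D)g(0)<0$.
Let $\rho\in\cC^\infty_0(B_\var)$, $\var<1$, be non-negative with integral $1$,
and let $\check\rho(x)=\rho(-x)$. Define
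\begin{equation}\label{2.5}
f=g*\rho*\check\rho,\qquad\text{so that}\qquad
f(x-y)=\iint g\big((x-a)-(y-b)\big)\rho(a)\rho(b)\,da\,db .
\end{equation}
The second formula shows that $f\in\PD(B_R)$. The function $f$ is real and smooth
on $\R^n$. Since $g$ is of class $\cC^6$, we have $P(D)f(0)<0$ for $\var$ small.
By Lemma \ref{l1.5}\,(i), $f$ is not locally extendable.
\end{proof}

\begin{rem}
A function on a symmetric neighborhood $V$ of $0$ is sometimes called positive
definite if \eqref{0.1} holds whenever all the differences $x_j-x_k$ lie in $V$.
Such a configuration has a translate contained in $V$. So Theorem \ref{t0.1},
applied to $\Omega=V$, also gives counterexamples for this notion on every
bounded open $V$.
\end{rem}

\subsection{Generic and maximal counterexamples}\label{s2.2}
Let $f$ and $P$ be as in \eqref{0.3}, and let $\delta>0$. For a mollifier $\rho$
supported in a small enough ball, the formula
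\begin{equation}\label{2.6}
\lambda(h):=P(D)(h*\rho*\check\rho)(0)=\int h\,\phi\,dx
\end{equation}
defines a function $\phi\in\cC^\infty_0(B_\delta)$ with
\begin{equation}\label{2.7}
\lambda(f)<0,\qquad
\lambda(e^{ix\cdot\xi})=P(\xi)\,|\widehat\rho(\xi)|^2\geqslant0
\quad\text{for all }\xi\in\R^n.
\end{equation}

\begin{proof}[Proof of Theorem \ref{t0.1}\,{\rm(ii)}]
Assume that $B_\delta\subset\Omega-\Omega$. Let $E_\delta$ be the set of
$h\in\PD(\Omega)$ which agree on $B_\delta$ with an element of $\PD(\R^n)$.
It is enough to prove that $E_\delta$ is closed and has empty interior.

If $h_j\in E_\delta$ converge to $h$, the corresponding elements of $\PD(\R^n)$
are uniformly bounded, and equicontinuous by \eqref{0.4}. Ascoli's theorem then
gives $h\in E_\delta$.

Now let $h\in\PD(\Omega)$ and $\theta>0$. The function
$h_\xi=h+\theta e^{ix\cdot\xi}f$ lies in $\PD(\Omega)$ and satisfies
$|h_\xi-h|\leqslant\theta f(0)$. If $h_\xi\in E_\delta$, then
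$e^{-ix\cdot\xi}h_\xi\in E_\delta$, and so
$\lambda(e^{-ix\cdot\xi}h_\xi)\geqslant0$ by \eqref{0.2} and \eqref{2.7}.
But the Riemann--Lebesgue lemma gives
\[
\lambda(e^{-ix\cdot\xi}h_\xi)=\lambda(e^{-ix\cdot\xi}h)+\theta\lambda(f)
\longrightarrow\theta\lambda(f)<0\qquad\text{as }|\xi|\to\infty .
\]
Hence $h_\xi\notin E_\delta$ for large $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t0.1}\,{\rm(iii)}]
Let $T$ be the set of $t\geqslant1$ for which some $h\in\PD(t\Omega)$ is smooth
near $0$ and has the same Taylor series there as $f$. We have $1\in T$.
For such an $h$, we apply Lemma \ref{l1.5}\,(ii) to the kernel $h(x-y)$ and to
the functions $h(\cdot-y)$. We find that $h$ is smooth on $t(\Omega-\Omega)$ and
\[
|\partial^\alpha h|^2\leqslant f(0)\,|\partial^{2\alpha}f(0)|
\qquad\text{for all }\alpha .
\]
Put $t_*=\sup T$. The sets $t\Omega$ increase to $t_*\Omega$ as $t\uparrow t_*$,
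where $t_*\Omega=\R^n$ if $t_*=\infty$. By Ascoli's theorem there is a smooth
$h_*\in\PD(t_*\Omega)$ with the same Taylor series at $0$ as $f$.
Lemma \ref{l1.5}\,(i) and \eqref{0.3} force $t_*<\infty$. By the definition of
$t_*$, the function $x\mapsto h_*(t_*x)$ has the required property.
\end{proof}

Dually, the Fej\'er--Riesz factorization fails for band-limited functions of
several variables, however much the bandwidth of the factors is enlarged.

\begin{cor}\label{c2.4}
Let $n\geqslant2$ and $\delta,R>0$. There is a non-negative Schwartz function on
$\R^n$ with spectrum in $B_\delta$ which is not of the form $\sum_j|g_j|^2$ with
$g_j\in L^2(\R^n)$ of spectrum in $B_R$.
\end{cor}

\begin{proof}
Take $\Omega=B_R$ and the function
$P|\widehat\rho|^2=\int e^{ix\cdot\xi}\phi(x)\,dx$ of \eqref{2.7}. Suppose it
equals $\sum_j|g_j|^2$, where $g_j=\int e^{ix\cdot\xi}\mu_j(x)\,dx$ with
$\mu_j\in L^2(B_R)$. Then $\sum_j\|\mu_j\|^2_{L^2}<\infty$, and
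$\phi(x)=\sum_j\int\mu_j(x+y)\overline{\mu_j(y)}\,dy$ with uniform convergence.
Hence
$\lambda(f)=\sum_j\iint f(x-y)\mu_j(x)\overline{\mu_j(y)}\,dx\,dy\geqslant0$,
contrary to \eqref{2.7}.
\end{proof}

\subsection{Denjoy--Carleman classes}\label{s2.3}
Let $(A_k)_{k\in\N}$ be a positive log-convex sequence with $A_0=1$. We write
$f\in\cC^A$ if $f$ is smooth and, for some $C>0$, satisfies
$|\partial^\alpha f|\leqslant C^{|\alpha|+1}A_{|\alpha|}$ on its domain for all
$\alpha$. By the Denjoy--Carleman theorem \cite[\S1.3]{Ho}, there are two cases.
If $\sum_kA_k/A_{k+1}=\infty$, a function of $\cC^A$ on a connected open set is
determined by its Taylor series at one point. Otherwise $\cC^A$ contains
non-zero non-negative functions with arbitrarily small compact support.

\begin{thm}\label{t2.5}
Let $n\geqslant2$ and let $\Omega\subset\R^n$ be a bounded connected open set.
Every function in $\PD(\Omega)\cap\cC^A$ extends to an element of $\PD(\R^n)$ if
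and only if $\sum_kA_k/A_{k+1}=\infty$. When the series converges,
$\PD(\Omega)\cap\cC^A$ contains a function which is not locally extendable.
\end{thm}

\begin{proof}
If the series converges, we choose $\rho\in\cC^A$ in \eqref{2.5}. Putting all
derivatives on $\rho$ shows that $f\in\cC^A$ on $\Omega-\Omega$.

The converse is known (cf.\ \cite{De,Es,Nu}), and we recall the argument.
Let $f\in\PD(\Omega)\cap\cC^A$. The form $L(p)=p(D)f(0)$ satisfies
$L(|p|^2)\geqslant0$, as in \eqref{2.2}. The sequence $A_k^{1/k}$ is
non-decreasing and $A_k^{1/k}\leqslant A_k/A_{k-1}$. So the divergence of the
series gives Carleman's condition
\[
\sum_{k\geqslant1}L(\xi_j^{2k})^{-1/2k}=\infty\qquad\text{for }j=1,\dots,n .
\]
Nussbaum's theorem \cite{Nu}, \cite[Theorem 14.19]{Sm3} states that a form with
these two properties is integration against a positive measure $\nu$. Let $F$ be
the function \eqref{0.2} associated with $\nu$. It has the same Taylor series at
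$0$ as $f$. The even moments of $\nu$ are bounded in terms of $A_{2k}$, and the
odd ones are estimated by the Cauchy--Schwarz inequality. It follows that $F$ and
$f$ both lie in the class of the shifted sequence $(A_{k+1}/A_1)_k$, which is
again quasi-analytic. Since $\Omega-\Omega$ is connected, $f=F$ there.
\end{proof}

In particular there are counterexamples in every Gevrey class of order $>1$.

\section{Positive definite functions on unbounded domains}\label{s3}

In this Section we classify the convex domains with the extension property. For
an open set $\Omega\subset\R^n$, let $b(\Omega)$ be the dimension of the space of
linear forms which are bounded on $\Omega$. We begin with the classical theorem
on strips, including a proof in the form we need.

\begin{lemma}\label{l3.1}
Let $a>0$ and $\Sigma=[0,a[\,\times\R^{n-1}$. A continuous function $f$ on
$\Sigma-\Sigma$ which satisfies \eqref{0.1} for points of $\Sigma$ extends to an
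element of $\PD(\R^n)$.
\end{lemma}

\begin{proof}
There is a Hilbert space spanned by vectors $e(x)$, $x\in\Sigma$, with
$\langle e(x),e(x')\rangle=f(x-x')$. The formula $U(y)e(t,y')=e(t,y+y')$ defines
a unitary representation of $\R^{n-1}$. For $0<h<a$, the map
$e(t,y)\mapsto e(t+h,y)$ is an isometry on the closed span of the vectors with
$t<a-h$. Extending it by zero on the orthogonal complement, we obtain a
contraction $T$ which commutes with $U$. Write $T^{[k]}=T^k$ for $k\geqslant0$
and $T^{[k]}=(T^*)^{-k}$ for $k<0$, and put
\[
F_h(kh,y)=\big\langle T^{[k]}U(y)e(0),e(0)\big\rangle .
\]
By Sz.-Nagy's dilation theorem \cite[Chapter I]{SF}, the operators $T^{[k]}$ are
the compressions of the powers of a unitary operator. As they commute with $U$,
the function $F_h$ is positive definite on $h\Z\times\R^{n-1}$. It agrees with
$f$ where $|k|h<a$.

Let $F$ be a pointwise cluster point of the bounded sequence $F_{2^{-j}}$. It is
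positive definite on the dense subgroup $\Z[\frac12]\times\R^{n-1}$, and agrees
with $f$ wherever both are defined. By \eqref{0.4} it is uniformly continuous.
Its continuous extension to $\R^n$ is the desired function.
\end{proof}

\begin{thm}\label{t3.2}
An open set $\Omega\subset\R^n$ with $b(\Omega)\geqslant2$ carries a smooth
positive definite function which is not locally extendable. A convex open set
$\Omega$ has the extension property if and only if $b(\Omega)\leqslant1$.
\end{thm}

\begin{proof}
If $b(\Omega)\geqslant2$, there is a linear surjection $\pi:\R^n\to\R^2$ such
that $\pi(\Omega)$ is bounded. Let $f$ be given by Theorem \ref{t0.1}\,(i) for
$\pi(\Omega)$. Then $f\circ\pi\in\PD(\Omega)$. Restricting to a plane which $\pi$
maps isomorphically onto $\R^2$, we see that $f\circ\pi$ is not locally
extendable.

Now let $\Omega$ be convex, and put $S=\Omega-\Omega$. Let $H$ be the common
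kernel of the linear forms bounded on $\Omega$. By the bipolar theorem
$H\subset\overline{S}$. Since $S$ is open, convex and contains $0$, it follows
that $S+H=S$. For each $z\in S$, the set $\Omega$ contains a translate of the
segment $[0,z]$. By convexity it therefore contains a translate of every sum
\begin{equation}\label{3.1}
\sum_j\theta_j\,[0,z_j],\qquad z_j\in S,\quad\theta_j\geqslant0,\quad
\sum_j\theta_j=1 .
\end{equation}

If $b(\Omega)=0$, then $S=\R^n$. By \eqref{3.1}, every finite set has a translate
in $\Omega$. Hence $\PD(\Omega)=\PD(\R^n)$.

If $b(\Omega)=1$, we may choose linear coordinates in which
$S=\,]-a,a[\,\times\R^{n-1}$. Let $x_j=(t_j,y_j)$, $1\leqslant j\leqslant l$, be
points of the strip $\Sigma$ of Lemma \ref{l3.1}. Choose $t<a$ and
$\theta\in\,]0,1[$ with $\max_jt_j\leqslant(1-\theta)t$. Then all the $x_j$ lie
in
\[
(1-\theta)\,\big[0,(t,0)\big]+\sum_{j=1}^l\frac{\theta}{l}\,
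\big[0,(0,\,l\theta^{-1}y_j)\big],
\]
which is of the form \eqref{3.1}. Thus every $f\in\PD(\Omega)$ satisfies the
hypothesis of Lemma \ref{l3.1}, and so it extends.
\end{proof}

\section{Positive definite kernels on homogeneous manifolds}\label{s4}

We now impose a symmetry and allow the space to be curved. Section \ref{s4.1}
provides an invariant version of Lemma \ref{l2.2}. In Section \ref{s4.2} we
rescale the metric and reduce the problem to the tangent space.

\subsection{Invariant jets}\label{s4.1}

\begin{lemma}\label{l4.1}
Let $n\geqslant2$, and let $K\subset O(n)$ be a closed subgroup which is not
transitive on the unit sphere. For some $m$ there exist a non-negative
$P\in\cP_{2m}$ and a $K$-invariant admissible form $L$ on $\cP_{2m}$ with
$L(P)<0$.
\end{lemma}

\begin{proof}
The group $K'=K\cup(-K)$ is not transitive on the sphere either. Indeed, each of
its orbits is the union of two closed $K$-orbits, and the sphere is connected.
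Invariant polynomials separate the orbits of a compact group, so there is a real
$K'$-invariant polynomial $q$ which is not constant on the sphere. Hence at some
point $\xi_0$ of the sphere, the invariant map
\[
\Phi(\xi)=\big(|\xi|^2-1,\;q(\xi)-q(\xi_0)\big)\in\R^2
\]
vanishes and is a submersion. Choose a linear map $A:\R^2\to\R^n$ with
$d\Phi_{\xi_0}A=\mathrm{Id}$.

Let $f_0,P_0$ be given by Theorem \ref{t0.1}\,(i) for the unit disc. Put
$L_0(p)=p(D)f_0(0)$ for all polynomials $p$ in $\eta\in\R^2$. Since $f_0$ is
real and positive definite on the disc, $L_0$ is real on real polynomials and
non-negative on squares. Moreover $L_0(P_0)<0$.

Set $P=P_0(\Phi/\var)$. As $\var\to0$, the polynomials
$\eta\mapsto P(\xi_0+\var A\eta)$ have bounded degree and converge to $P_0$.
So $L_0$ is negative on them for small $\var$. We fix such an $\var$, take
$2m\geqslant\deg P$, and define
\[
L(p)=\int_{K'}L_0\big(\eta\mapsto p(k(\xi_0+\var A\eta))\big)\,dk
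+\theta\int_{\R^n}p\,e^{-|\xi|^2}d\xi ,
\]
where $dk$ is the Haar probability measure. For $\theta>0$ this form is
admissible and $K'$-invariant. Since $P$ is $K'$-invariant, $L(P)<0$ for
$\theta$ small.
\end{proof}

\subsection{Rescaling to the tangent space}\label{s4.2}
Let $(X,g)$ be a connected Riemannian manifold of dimension $n$, on which a Lie
group $G$ acts transitively by isometries. We fix $o\in X$, identify $T_oX$ with
$\R^n$ isometrically, and write $\exp=\exp_o$. Let $K\subset O(n)$ be the closure
of the image of the isotropy representation at $o$.

\begin{thm}\label{t4.2}
Assume that $n\geqslant2$ and that $K$ is not transitive on the unit sphere.
Then there is a continuous $G$-invariant kernel, defined near the diagonal of
$X\times X$ and positive definite on a ball around $o$, which does not agree near
$(o,o)$ with any $G$-invariant positive definite kernel on $X$.
\end{thm}

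\begin{proof}
Let $m,P,L$ be as in Lemma \ref{l4.1}. The polynomial $\varphi_L$ of \eqref{2.1}
is $K$-invariant. Choose a smooth map $\sigma$ from a neighborhood of $0\in\R^n$
to $G$ with $\sigma(0)=e$ and $\sigma(v)o=\exp v$. The map
$\Theta(u,v)=\exp^{-1}(\sigma(v)^{-1}\exp u)$ satisfies $\Theta(u,0)=u$ and
$\Theta(v,v)=0$. Therefore
\begin{equation}\label{4.1}
\var^{-1}\Theta(\var u,\var v)\longrightarrow u-v
\qquad\text{in $\cC^\infty_{\rm loc}(\R^n\times\R^n)$, as }\var\to0 .
\end{equation}
We work in the coordinates $u\mapsto\exp(\var u)$. In these coordinates the
metric $\var^{-2}g$ converges to the Euclidean metric in $\cC^\infty_{\rm loc}$.

\emph{Construction of the kernel.} For $y=\gamma o$ and $x$ close to $y$, the
number $\varphi_L\big(\var^{-1}\exp^{-1}(\gamma^{-1}x)\big)$ does not depend on
the choice of $\gamma\in G$. It defines a smooth invariant kernel near the
diagonal. Let $Q_\var$ be its symmetrization. By \eqref{4.1}, in our coordinates
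$Q_\var$ converges to $\varphi_L(u-v)$ in $\cC^\infty_{\rm loc}$. So for small
$\var$ it satisfies Condition \ref{co1}, with constants independent of $\var$.

Let $W_t$ be the Sobolev kernel of $(X,t^{-2}g)$. For small $t$, the chart
$u\mapsto\exp(tu)$ is nearly flat for this metric. We set
\begin{equation}\label{4.2}
\cK_\var=Q_\var+r^{2m+1}\,W_{r\var}.
\end{equation}
This kernel is $G$-invariant, and in our coordinates it has the form \eqref{1.6}.
By Proposition \ref{p1.4} we can fix $r>0$ such that, for all small $\var$, the
kernel $\cK_\var$ is positive definite on the geodesic ball of radius $r\var$
around $o$, and
\begin{equation}\label{4.3}
\re\Big(P(D_u)\,\cK_\var(\exp\var u,o)\big|_{u=0}\Big)\leqslant\tfrac12L(P)<0 .
\end{equation}
By Lemma \ref{l1.3}\,(ii), the derivatives
$\partial_u^\alpha\partial_v^\beta\cK_\var$ with $|\alpha|,|\beta|\leqslant N$
are continuous near $(0,0)$, and their values at $(0,0)$ are bounded
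independently of $\var$.

\emph{Non-extension.} Suppose that, along a sequence $\var\to0$, the kernel
$\cK_\var$ agrees near $(o,o)$ with an invariant positive definite kernel
$F_\var$ on $X$. By Lemma \ref{l1.5}\,(ii), every $h\in\cH_{F_\var}$ is of class
$\cC^N$ near $o$, and
\[
|\nabla^jh(o)|\leqslant C\|h\|\qquad\text{for }j\leqslant N .
\]
Here the norms of tensors are taken with respect to $\var^{-2}g$, and $C$ does
not depend on $\var$. The group $G$ acts unitarily on $\cH_{F_\var}$, so the same
bounds hold at every point of $X$.

We apply this to $h=F_\var(\cdot,o)$, whose squared norm $\cK_\var(o,o)$ is
bounded. It follows that the functions $\psi_\var(u)=F_\var(\exp\var u,o)$ are
bounded in $\cC^N(B_R)$ as $\var\to0$, for every $R$. Since $N=2m+1$, a
subsequence converges in $\cC^{2m}_{\rm loc}(\R^n)$ to a function $\psi$. By
invariance and \eqref{4.1},
\[
F_\var(\exp\var u,\exp\var v)=\psi_\var\big(\var^{-1}\Theta(\var u,\var v)\big)
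\longrightarrow\psi(u-v)\qquad\text{for all }u,v\in\R^n .
\]
Thus $\psi\in\PD(\R^n)$. But \eqref{4.3} gives $\re P(D)\psi(0)<0$, which
contradicts Lemma \ref{l1.5}\,(i). Hence $\cK_\var$ has the required properties
for every sufficiently small $\var$.
\end{proof}

The first consequence is a converse to Rudin's theorem on radial functions.

\begin{cor}\label{c4.3}
Let $n\geqslant2$, and let $K\subset O(n)$ be a closed subgroup. Every
$K$-invariant function in $\PD(B_1)$ extends to an element of $\PD(\R^n)$ if and
only if $K$ is transitive on the unit sphere.
\end{cor}

\begin{proof}
If $K$ is transitive, the invariant functions are radial. By \cite{Ru2}, a radial
element of $\PD(B_1)$ extends to a radial element of $\PD(\R^n)$.

If $K$ is not transitive, we apply Theorem \ref{t4.2} to $X=\R^n$ and
$G=K\ltimes\R^n$. After a dilation we obtain a $K$-invariant $f\in\PD(B_1)$ whose
germ has no $K$-invariant extension. Then it has no extension at all, since one
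could average it over $K$.
\end{proof}

\begin{cor}\label{c4.4}
{\rm(i)} Let $G$ be a connected Lie group with $\dim G\geqslant2$. There is a
continuous function $f$ near the identity such that $f(y^{-1}x)$ is a positive
definite kernel on a neighborhood of the identity, but the germ of $f$ is not the
germ of a positive definite function on $G$.

{\rm(ii)} On a Riemannian symmetric space of rank at least two, there is a
locally defined invariant positive definite kernel whose germ is not the germ of
an invariant positive definite kernel on the whole space.
\end{cor}

\begin{proof}
For (i), let $G$ act on itself with a left invariant metric, so that $K$ is
trivial. For (ii), the isotropy group of a symmetric space of dimension at least
two is transitive on the unit sphere only in rank one. In both cases
Theorem \ref{t4.2} applies.
\end{proof}

\begin{rem}
By Corollary \ref{c4.4} and Krein's theorem, $\R$ is the only non-trivial simply
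connected Lie group on which every germ of a continuous positive definite
function extends. Theorem \ref{t4.2} makes no assertion about two-point
homogeneous spaces.
\end{rem}

\end{document}
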